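\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vo}{v^{\circ}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}

\title{The vanishing viscosity limit for BV perturbations of a large shock}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider an $n\times n$ system of conservation laws with viscosity $\eps u_{xx}$ and a Lax shock of arbitrary strength whose viscous profile is spectrally stable. For all perturbations of the profile that are small in $\BV$, we prove a total variation bound and an $L^1$ stability estimate, both uniform in time and in $\eps$, and we show that the whole family of solutions converges as $\eps\to0$. No genuine nonlinearity, entropy, or decay at infinity is assumed. As far as we know, this extends the Bianchini--Bressan theorem to a large shock in a general system for the first time.

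The proof cuts the line at the shock and controls the coupling of the two sides through the total variation in time. The spectral facts it needs are derived in the Appendix.
\end{abstract}

\section{Introduction}

We prove uniform $\BV$ bounds and convergence, as $\eps\to0$, for solutions of
\begin{equation}\label{eq:visc}
\begin{aligned}
 u^\eps_t+f(u^\eps)_x&=\eps u^\eps_{xx}, &&(t,x)\in(0,\infty)\times\R,\\
 u^\eps(0,x)&=\Phi(x/\eps)+\varphi(x), &&x\in\R .
\end{aligned}
\end{equation}
The flux $f:\R^n\to\R^n$ is smooth, $\Phi$ is the viscous profile of a Lax shock of \emph{arbitrary strength}, and $\varphi$ is \emph{any} function with small $\BV$ norm.

\begin{maintheorem}
Let $Df$ have real distinct eigenvalues at the two end states of the shock, and let $\Phi$ be spectrally stable. If $\varphi$ is small in $\BV$, then $u^\eps(t)$ stays $\BV$-close to a translate of $\Phi(\cdot/\eps)$ and depends Lipschitz continuously on $\varphi$ in $L^1$, uniformly in $t$ and $\eps$. As $\eps\to0$, the functions $u^\eps$ converge to a global weak solution of $u_t+f(u)_x=0$ that contains one large shock.
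\end{maintheorem}

The precise version is Theorem~\ref{thm:main}. Our strategy comes from the work of Badwaik and Ruf \cite{BR} on scalar laws with a discontinuous, strictly monotone flux. They cut the line at each interface, control the interface terms by a bound on the \emph{temporal} total variation, and use the monotonicity to exchange the roles of $x$ and $t$. Here the interface is the shock layer, and monotonicity is replaced by the fact that the shock is noncharacteristic. Inside the layer $u_x$ is large for all time, but the time derivative in the frame of the shock turns out to be integrable there. We estimate this derivative first and then recover $u_x$ by solving the equation as an ODE in $x$.

\subsection{Background on large shocks}
The inviscid theory near a large shock is classical. Solutions with small $\BV$ perturbations of strong shocks were constructed by Chern \cite{Chern}, Schochet \cite{Schochet}, and Corli and Sabl\'e-Tougeron \cite{CST}. Their $L^1$ stability was studied by Bressan and Colombo \cite{BC}, Lewicka and Trivisa \cite{LT}, and Lewicka \cite{Lewicka}. These works use the Glimm scheme or front tracking and do not identify the solutions as viscous limits.

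For fixed viscosity, Zumbrun and Howard \cite{ZH} and Mascia and Zumbrun \cite{MZ} showed that spectral stability of a profile of any amplitude implies its nonlinear stability. The perturbations there are small in $L^1$, among other norms. This does not reach the limit $\eps\to0$: after rescaling to unit viscosity, $\varphi$ becomes $\varphi(\eps\,\cdot)$, whose $L^1$ norm is of order $1/\eps$. The $\BV$ norm is invariant under this scaling.

\subsection{Background on vanishing viscosity limits}
For general strictly hyperbolic systems, Bianchini and Bressan \cite{BB} proved uniform $\BV$ bounds, $L^1$ stability and convergence when the total variation of the data is small; see \cite{Bsurvey} for a survey. For certain $2\times2$ systems, compensated compactness \cite{DiPerna} gives convergent subsequences for large data, but neither $\BV$ bounds nor uniqueness of the limit. Relative entropy methods have recently given inviscid limits toward small $\BV$ solutions of the barotropic Euler equations \cite{CKV}.

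A second line of work starts from a piecewise smooth inviscid solution and uses matched expansions. Goodman and Xin \cite{GX} and Yu \cite{Yu} treated weak shocks. Rousset \cite{Rousset} treated a strong shock under an Evans function condition, and Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} did so in several dimensions. These results allow the smooth part to be large, but they hold only while the solution remains piecewise smooth with noninteracting shocks.

The papers \cite{BB} and \cite{Rousset} are the closest to ours. We allow a large shock, as in \cite{Rousset}. As in \cite{BB}, the result is global in time and admits infinitely many small shocks, which may form, interact, and hit the large one.

Several of our tools have known origins. The plan of decomposing into scalar waves that are exact on traveling profiles, and of bounding transversal and same-family interactions, is due to \cite{BB}. In place of the center manifolds used there, we apply the classical diagonalization of a linear ODE with an exponential dichotomy \cite{Coppel}. The determinant in Lemma~\ref{lem:scalar} goes back to Karlin and McGregor \cite{KM} and is a two-point relative of the area functional of \cite{BB}. The exponential weights are those of Sattinger \cite{Sattinger}. The convergence proof adapts Bressan's error formula for Lipschitz semigroups \cite{Bbook}.

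\subsection{Outline of the paper}
Section~\ref{sec:prelim} states the hypotheses. In Section~\ref{sec:frame} we pass to the frame of the shock and express $u_x$ through $u_t$. Section~\ref{sec:est} estimates the linearized equation, first on $\R^-$ and $\R^+$ and then in the layer, and deduces the bound on the temporal variation. The main theorem is stated and proved in Section~\ref{sec:main}. Section~\ref{sec:example} checks the hypotheses for a family of shocks of arbitrary strength, and Section~\ref{sec:concl} lists open questions. Appendix~\ref{app} proves two lemmas on the profile.

\section{Preliminaries}\label{sec:prelim}

Let $u^-,u^+$ be the end states of the shock and $s$ its speed. Replacing $f(u)$ by $f(u)-su$ and $x$ by $x-st$, we assume $s=0$. Our hypotheses are the following.

\begin{itemize}
\item[(H1)] The matrices $A^\pm=Df(u^\pm)$ have real eigenvalues $\lambda_1^\pm<\dots<\lambda_n^\pm$, with eigenvectors $r_i^\pm$. For some $p$, the Lax inequalities $\lambda^-_{p-1}<0<\lambda^-_p$ and $\lambda^+_p<0<\lambda^+_{p+1}$ hold (indices $0$ and $n+1$ are ignored).
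\item[(H2)] There is a solution of $\Phi'=f(\Phi)-f(u^-)$ with $\Phi(\pm\infty)=u^\pm$.
\item[(H3)] With $A_0=Df(\Phi)$ and $L_0z=z''-(A_0z)'$:
\begin{itemize}
\item[(a)] $L_0$ has no $L^2$ eigenvalue $\mu\neq0$ with $\Re\mu\ge0$;
\item[(b)] every bounded solution of $z'=A_0z$ is a multiple of $\Phi'$;
\item[(c)] $r_1^-,\dots,r_{p-1}^-,\ u^+-u^-,\ r_{p+1}^+,\dots,r_n^+$ form a basis of $\R^n$.
\end{itemize}
\end{itemize}

\begin{remark}
(H3) is the usual Evans function condition of \cite{GZ,ZH} written out: (b) is transversality of the profile and (c) is the Liu--Majda condition. Nothing is assumed about $Df$ along the profile.
\end{remark}

Fix $\kappa>0$ such that $8\kappa$ is at most each of the numbers $|\lambda_i^\pm|$ and $\lambda_{i+1}^\pm-\lambda_i^\pm$. Then
\begin{equation}\label{eq:decay}
 |\Phi-u^\pm|+|\Phi'|+|\Phi''|\le Ce^{-4\kappa|x|}\qquad\text{on }\R^\pm .
\end{equation}
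Constants $C$, including those implicit in $O(\cdot)$, depend only on $f$ and $\Phi$. We write $\|\cdot\|$ for the norm of $L^1(\R)$, $\tn{\cdot}$ for the norm of $L^1((0,T)\times\R)$, and
\[
 \|\varphi\|_{\BV}=\|\varphi\|_\infty+\TV(\varphi),\qquad
 |z|_{\loc}=\int_\R e^{-\kappa|x|}\big(|z|+|z_x|\big)\dd x,\qquad
 N(z)=\int_0^T|z(t)|_{\loc}\dd t .
\]
We fix smooth cutoffs $0\le\chi_\pm\le1$ with $\chi_\pm=0$ for $\pm x\le0$ and $\chi_\pm=1$ for $\pm x\ge1$. We also fix a functional $\ell(z)=\int\vartheta\cdot z\dd x$ with $\vartheta\in C_c^\infty(\R;\R^n)$ and $\ell(\Phi')=1$. The spaces $L^1_\beta$ and $W^{1,1}_\beta$ are defined with the measure $e^{\beta|x|}\dd x$.

\begin{lemma}[Solving in $x$]\label{lem:ode}
Let $\beta\in\{0,2\kappa\}$. If $\|A-A_0\|_\infty$ is small enough, then $z\mapsto(z'-Az,\ell(z))$ is an isomorphism from $W^{1,1}_\beta$ onto $L^1_\beta\times\R$, and its inverse has norm at most $C$.
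\end{lemma}

Call the $i$th family \emph{outgoing} on $\R^\pm$ if $\pm\lambda_i^\pm>0$, and \emph{incoming} otherwise. Define matrices $J^\pm$ by $J^\pm r_i^\pm=-r_i^\pm$ for outgoing and $J^\pm r_i^\pm=r_i^\pm$ for incoming families. Let $\rho$ be smooth, zero near $0$, and equal to $|x|$ for $|x|\ge1$. Set $W=\exp(\kappa\rho J^\pm)$ on $\R^\pm$ and
\[
 \|z\|_Y=\|Wz\|,\qquad \|z\|_{Y^1}=\|Wz\|_{W^{1,1}} .
\]
Then $L^1_\kappa\subset Y\subset L^1_{-\kappa}$ and $|z|_\loc\le C\|z\|_{Y^1}$.

\begin{lemma}[Decay in the weighted space]\label{lem:semi}
$L_0$ generates an analytic semigroup on $Y$, with $\|e^{tL_0}\|_{Y\to Y^1}\le Ct^{-1/2}$ for $t\le1$. There is a bounded projection $\Pi$ of $Y$ onto $\R\Phi'$ that commutes with the semigroup and satisfies
\[
 \int_0^\infty\|e^{tL_0}(I-\Pi)\|_{Y\to Y^1}\dd t<\infty .
\]
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}. The next result is used only for the convergence statement.

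\begin{theorem}[Bianchini and Bressan {\cite[Theorem 1]{BB}}]\label{thm:BB}
Let $Df(u^*)$ have real distinct eigenvalues and let $\|\bar u-u^*\|_\BV$ be small enough. Then the solutions of $u_t+f(u)_x=\eps u_{xx}$ with datum $\bar u$ are global and uniformly bounded, and they converge in $L^1_\loc$ at each time as $\eps\to0$.
\end{theorem}

\section{The viscous problem in the frame of the shock}\label{sec:frame}

By scaling we take $\eps=1$ until Section~\ref{sec:main}. Let $\delta=\|\varphi\|_\BV$ be small. The function $U=u-\Phi$ solves $U_t-U_{xx}=-(f(\Phi+U)-f(\Phi))_x$. Duhamel's formula and the bound $\|\partial_xe^{t\partial_x^2}\|_{L^1\to L^1}\le Ct^{-1/2}$ give the standard short time estimates
\begin{equation}\label{eq:short}
 \sup_{0\le t\le1}\|U(t)\|_\BV+\|U_{xx}(1)\|\le C\delta .
\end{equation}
They also show that the linearized flow is bounded in $L^1$ for $t\le1$ and that $U(t,-\infty)$ is constant. The solution continues as long as it is bounded. For $t>0$ it is smooth, and $U_x$ is \emph{regular}, meaning that it and all its derivatives are continuous in $t$ with values in $L^1$.

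We now reset the clock so that $t=1$ becomes $t=0$. We follow the shock along a curve $X(t)$ with $X(0)=0$ and speed $\sigma=X'$. From here on $u(t,x)$ stands for $u(t,X(t)+x)$, so that
\[
 u_t+(f(u)-\sigma u)_x=u_{xx}.
\]
Put
\[
 U=u-\Phi,\quad v=u_x,\quad w=u_t,\quad A=Df(u)-\sigma I,\quad \cL z=z_t+(Az-z_x)_x .
\]
The equation and its derivatives in $x$ and $t$ read
\begin{equation}\label{eq:basic}
 v_x-Av=w,\qquad \cL v=0,\qquad \cL w=\sigma'v .
\end{equation}
We choose $X$ so that $\ell(w)=0$. Since $w=(U_x-f(\Phi+U)+f(\Phi))_x+\sigma v$, this is the ODE
\[
 X'=\sigma=-\ell\big((U_x-f(\Phi+U)+f(\Phi))_x\big)\big/\ell(v).
\]
It can be solved while $\|U\|_\infty$ is small, because then $\ell(v)\ge1/2$. It gives $|\sigma|\le C\|U\|_\infty$, and \eqref{eq:short} gives $\|w(0)\|\le C\delta$.

We work on an interval $[0,T]$ on which
\begin{equation}\label{eq:boot}
 \|U(t)\|_\BV+\|w(t)\|\le\theta ,
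\end{equation}
where $\theta$ is a small constant to be fixed later. No constant $C$ depends on $\theta$ or $T$. From $U_{xx}=w+AU_x+(A-A_0)\Phi'$ we get $\|U_{xx}\|\le C\theta$, and hence
\begin{equation}\label{eq:sup}
 |\sigma|+\|U_x\|_\infty+\|A-A_0\|_{W^{1,\infty}}\le C\theta .
\end{equation}

We read the first identity in \eqref{eq:basic} as an ODE in $x$ with forcing $w$. It splits $v$ into a small part determined by $w$ and a localized part whose variation in time is controlled by $w$ and $\sigma'$.

\begin{lemma}[Splitting of $u_x$]\label{lem:split}
We have $v=\vo+\psi$, where $\vo_x-A\vo=w$, $\ell(\vo)=0$, $\cL\vo=-\psi_t$, and
\[
 \|\vo\|+\|\vo\|_\infty\le C\|w\|,\qquad
 |\psi-\Phi'|\le C\theta e^{-2\kappa|x|},\qquad
 \|\psi_t\|\le C\big(|w|_\loc+|\sigma'|\big).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:ode} with $\beta=0$ defines $\vo$ and gives the first bound. The difference $\psi=v-\vo$ satisfies $\psi_x=A\psi$ and $\ell(\psi)=\ell(v)$. Hence $\cL\psi=\psi_t$, and so $\cL\vo=-\psi_t$. Next,
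\[
 (\partial_x-A)(\psi-\Phi')=(A-A_0)\Phi',\qquad \ell(\psi-\Phi')=\ell(U_x)=O(\theta),
\]
and Lemma~\ref{lem:ode} with $\beta=2\kappa$ gives the second bound. Finally, $(\partial_x-A)\psi_t=A_t\psi$ and $\ell(\psi_t)=\ell(w_x)$. Since $|A_t|\le C|w|+|\sigma'|$ and $|\psi|\le Ce^{-2\kappa|x|}$, the third bound follows.
\end{proof}

We will estimate $w$, $\vo$ and infinitesimal perturbations of $u$ together. To this end we consider regular functions $z$ such that
\begin{equation}\label{eq:lin}
 \cL z=a(t)v+h,\qquad \ell(z(t))=0,
\end{equation}
and we write $\mathcal I=\|z(0)\|+\tn{h}$ for the size of the data. Applying $\ell$ to the equation shows that
\begin{equation}\label{eq:a}
 \int_0^T|a|\dd t\le C\big(N(z)+\mathcal I\big).
\end{equation}

\section{Estimates for the linearized equation}\label{sec:est}

\subsection{Estimates on $\R^-$ and $\R^+$}

We start with scalar equations
\begin{equation}\label{eq:scalar}
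 \zeta_t+(\lambda\zeta-\zeta_x)_x=g,\qquad |\lambda(t,x)-\lambda^*|\le\kappa/2,\quad |\lambda_x|\le1,
\end{equation}
where $\lambda^*$ is one of the numbers $\lambda_i^\pm$. For a solution we set $S(\zeta)=\|\zeta(0)\|+\tn{g}$.

\begin{lemma}[Scalar interaction estimates]\label{lem:scalar}
Let $\zeta$ and $\eta$ be regular solutions of equations of the form \eqref{eq:scalar}.
\begin{itemize}
\item[(a)] We have $\sup_t\|\zeta(t)\|\le S(\zeta)$ and $N(\zeta)\le CS(\zeta)$.
\item[(b)] If the two values of $\lambda^*$ differ by at least $8\kappa$, let $P=\zeta(x)\eta(y)$. If the two equations have the same coefficient $\lambda(t,x)$, let $P=\zeta(x)\eta(y)-\eta(x)\zeta(y)$. In either case
\[
 \int_0^T\!\!\iint e^{-\kappa|x-y|}\big(|P|+|\nabla P|\big)\dd x\dd y\dd t\le CS(\zeta)S(\eta).
\]
\end{itemize}
By density, (a) holds for arbitrary integrable data and sources.
\end{lemma}

\begin{proof}
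We treat three cases at once: $P=\zeta$ on $\R$, and the two functions $P$ of (b) on $\R^2$. Each solves an equation $P_t+\operatorname{div}(bP)-\Delta P=F$, where $b$ is the coefficient $\lambda$, or the pair of coefficients evaluated at $x$ and $y$. Kato's inequality gives
\begin{equation}\label{eq:kato}
 \partial_t|P|+\operatorname{div}(b|P|)-\Delta|P|\le|F| .
\end{equation}
Integrating in the first case yields $\|\zeta(t)\|\le S(\zeta)$. Consequently $K_0:=\|P(0)\|_{L^1}+\|F\|_{L^1}$ equals $S(\zeta)$ in the first case and is at most $CS(\zeta)S(\eta)$ in the other two.

Let $\xi=x$ in the first case and $\xi=x-y$ in the others, and let $\omega=e^{-\kappa|\xi|}$. In the first two cases $b\cdot\nabla\xi$ has a fixed sign, say positive, and is at least $7\kappa$. The bounded function $\phi=\int_\xi^\infty e^{-\kappa|r|}\dd r$ then satisfies $b\cdot\nabla\phi+\Delta\phi\le-5\kappa\omega$. In the third case $|b\cdot\nabla\xi|\le\kappa$, and $\phi=1-\omega$ satisfies $b\cdot\nabla\phi+\Delta\phi\le-\kappa^2\omega$ off the diagonal. The singular part of $\Delta\phi$ lies on the diagonal, where $P=0$. In all cases, testing \eqref{eq:kato} with $\phi$ gives
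\[
 \int_0^T\!\!\int\omega|P|\le CK_0 .
\]

For the gradient, write $P_t-\Delta P+kP=(k-\operatorname{div}b)P-b\cdot\nabla P+F$ with a constant $k>0$. If $H_t$ is the heat kernel, then
\[
 c_k=\int_0^\infty e^{-kt}\int|\nabla H_t(z)|e^{2\kappa|z|}\dd z\dd t\longrightarrow0\qquad\text{as }k\to\infty .
\]
A translation by $z$ changes $\omega$ by at most the factor $e^{2\kappa|z|}$. Duhamel's formula therefore gives
\[
 \int_0^T\!\!\int\omega|\nabla P|\le c_k\Big(K_0+(k+2)\int_0^T\!\!\int\omega|P|+\|b\|_\infty\int_0^T\!\!\int\omega|\nabla P|\Big).
\]
We fix $k$ so large that the last term can be absorbed.
\end{proof}

Next we reduce the system on each side of the shock to such scalar equations. Fix one side, drop the sign from $\chi=\chi_\pm$, and use $r_1^\pm,\dots,r_n^\pm$ as the basis of $\R^n$. The matrix
\[
 M=Df(u^\pm+\chi U)-\sigma I
\]
is defined on the whole line and is $O(\theta)$-close to the diagonal matrix $A^\pm$. By \eqref{eq:decay} and \eqref{eq:sup},
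\begin{equation}\label{eq:AM}
 |A-M|+|(A-M)_x|\le Ce^{-4\kappa|x|}\qquad\text{on }\R^\pm .
\end{equation}

\begin{lemma}[Diagonalization in $x$]\label{lem:frame}
There are a matrix $Q(t,x)$ with columns $q_i$ and a matrix $\Lambda=\operatorname{diag}(\lambda_i(t,x))$ such that
\begin{equation}\label{eq:Q}
 Q_x=MQ-Q\Lambda ,
\end{equation}
and $Q-I$, $Q_t$, $Q_x$, $Q_{xx}$, $\Lambda-A^\pm$, $\Lambda_x$ are all $O(\theta)$. Moreover,
\begin{equation}\label{eq:K}
 \partial q_i(t,x)=\int K_i(t,x,y)\,\partial(\chi U)(t,y)\dd y,\qquad |K_i|\le Ce^{-2\kappa|x-y|},
\end{equation}
with the same kernel $K_i$ for the time derivative and for the space derivative $\partial$.
\end{lemma}

\begin{proof}
Let $B=Df(u^\pm+\chi U)-A^\pm=O(\theta)$. We look for $q=q_i$ with $i$th component $q^i=1$ and set $\lambda_i=(Mq)^i$. Then \eqref{eq:Q} becomes
\begin{equation}\label{eq:ric}
 q^j_x-(\lambda_j^\pm-\lambda_i^\pm)q^j=(Bq)^j-(Bq)^iq^j,\qquad j\ne i .
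\end{equation}
Note that $\sigma$ has dropped out. The operator on the left is inverted on $L^\infty$ by convolution with a kernel bounded by $e^{-8\kappa|x|}$. The contraction principle gives a unique small bounded solution. It is $O(\theta)$ and depends smoothly on $B\in L^\infty$.

Differentiating \eqref{eq:ric} in $t$ or in $x$ gives the same linear equation for $\partial q$,
\[
 (\partial q^j)_x-(\lambda_j^\pm-\lambda_i^\pm)\partial q^j=(\Gamma\partial q)^j+((\partial B)q)^j-((\partial B)q)^iq^j,
\]
with a matrix $\Gamma=O(\theta)$ and with $\partial B=D^2f(u^\pm+\chi U)\,\partial(\chi U)$. Since $e^{-8\kappa|\cdot|}*e^{-2\kappa|\cdot|}\le Ce^{-2\kappa|\cdot|}$, the Neumann series converges to a kernel as in \eqref{eq:K}. Now \eqref{eq:boot} bounds $Q_t$ and $Q_x$. The bounds for $\Lambda_x$ and $Q_{xx}$ follow from $\lambda_i=(Mq_i)^i$, \eqref{eq:Q} and \eqref{eq:sup}.
\end{proof}

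For a function $z$, define its components and their fluxes by
\[
 \zeta=Q^{-1}(\chi z),\qquad j^\zeta=\Lambda\zeta-\zeta_x .
\]
Equation \eqref{eq:Q} says exactly that $M\chi z-(\chi z)_x=Qj^\zeta$. Therefore
\begin{equation}\label{eq:zeta}
 (\chi z)_t+\big(M\chi z-(\chi z)_x\big)_x=Q\big(\zeta_t+j^\zeta_x\big)+\cW^\pm(z),\qquad
 \cW^\pm(z):=Q_t\zeta+Q_xj^\zeta .
\end{equation}
In particular each $\zeta_i$ solves an equation \eqref{eq:scalar}, with a coefficient $\lambda_i$ that does not depend on $z$. Let $S(z)$ be the sum of the quantities $S(\zeta_i)$ over all families and both sides, and let $\cW(z)=\tn{\cW^+(z)}+\tn{\cW^-(z)}$.

\begin{lemma}[Estimates on $\R^\pm$]\label{lem:outer}
If $z$ satisfies \eqref{eq:lin}, then
\begin{align}
 S(z)&\le C\big(\mathcal I+N(z)+\cW(z)\big),\label{eq:S}\\
 \cW(z)&\le C\big(\theta+S(w)+S(\vo)\big)S(z).\label{eq:W}
\end{align}
\end{lemma}

\begin{proof}
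By \eqref{eq:AM}, the left side of \eqref{eq:zeta} equals $\chi\cL z+O(e^{-4\kappa|x|})(|z|+|z_x|)$. Together with \eqref{eq:a} and $\|v\|\le C$, this gives \eqref{eq:S}.

For \eqref{eq:W}, let $\eta=Q^{-1}(\chi w)$ and $\nu=Q^{-1}(\chi\vo)$. By Lemma~\ref{lem:split},
\[
 (\chi U)_t=Q\eta,\qquad
 (\chi U)_x=Q\nu+\chi(\psi-\Phi')+\chi'U=Q\nu+O(\theta e^{-2\kappa|x|}).
\]
The equation $\vo_x-A\vo=w$ gives
\begin{equation}\label{eq:flux}
 \eta+j^\nu=Q^{-1}\big(\chi(M-A)\vo-\chi'\vo\big)=O(\theta e^{-2\kappa|x|}).
\end{equation}
The two derivatives in \eqref{eq:K} have the same kernel, so
\[
 \cW^\pm(z)(x)=\sum_{i,m}\int K_i(x,y)\,q_m(y)\,D_{im}(x,y)\dd y+O(\theta e^{-\kappa|x|})|j^\zeta(x)|,
\]
where
\[
 D_{im}(x,y)=\eta_m(y)\zeta_i(x)+\nu_m(y)j_i^\zeta(x).
\]
The remainder contributes at most $C\theta S(z)$, by Lemma~\ref{lem:scalar}(a). The terms with $m\ne i$ contribute at most $C(S(w)+S(\vo))S(z)$, by the first case of Lemma~\ref{lem:scalar}(b).

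For $m=i$ we drop the index and set
\[
 P^\eta=\zeta(x)\eta(y)-\eta(x)\zeta(y),\qquad P^\nu=\zeta(x)\nu(y)-\nu(x)\zeta(y).
\]
Since $(\lambda(x)-\partial_x)P^\nu=j^\zeta(x)\nu(y)-j^\nu(x)\zeta(y)$, we have the identity
\begin{equation}\label{eq:key}
 D_{ii}=P^\eta+(\lambda(x)-\partial_x)P^\nu+\big(\eta(x)+j^\nu(x)\big)\zeta(y).
\end{equation}
The second case of Lemma~\ref{lem:scalar}(b) bounds the contribution of the first two terms by $C(S(w)+S(\vo))S(z)$. By \eqref{eq:flux} and Lemma~\ref{lem:scalar}(a), the last term contributes at most $C\theta S(z)$.
\end{proof}

\subsection{Estimates in the shock layer}

It remains to bound the term $N(z)$ in \eqref{eq:S}, which couples the two sides. The weight $W$ is incompatible with a far field coupling between outgoing and incoming families, however small. Lemma~\ref{lem:frame} removes this coupling. We now write $Q^\pm,\Lambda^\pm,M^\pm$ for the matrices of the two sides, expressed in the original coordinates.

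\begin{lemma}[Estimate in the layer]\label{lem:inner}
If $\theta$ is small enough and $z$ satisfies \eqref{eq:lin}, then $N(z)\le C(\mathcal I+\cW(z))$.
\end{lemma}

\begin{proof}
\emph{Step 1: change of unknown.} Set
\[
 G=I+\sum_\pm\chi_\pm(Q^\pm-I),\qquad D=\sum_\pm\chi_\pm(\Lambda^\pm-A^\pm),\qquad \hat A=A_0+D,\qquad \hat z=G^{-1}z .
\]
The quantities $|\hat z|_\loc$ and $|z|_\loc$ are comparable. With $E=AG-G_x-G\hat A$ we compute
\[
 \cL z=G\big(\hat z_t+(\hat A\hat z-\hat z_x)_x\big)+\big[G_t\hat z+G_x(\hat A\hat z-\hat z_x)\big]+(E\hat z)_x .
\]
For $|x|\le1$, the matrices $E,E_x,G_t,G_x$ are $O(\theta)$. For $\pm x\ge1$, \eqref{eq:Q} gives
\[
 E=(A-M^\pm)Q^\pm-Q^\pm(A_0-A^\pm).
\]
There, $A-M^\pm=Df(\Phi+U)-Df(u^\pm+U)$ and $A_0-A^\pm=Df(\Phi)-Df(u^\pm)$. Hence $E$ and $E_x$ are $O(\theta e^{-4\kappa|x|})$. In the same region the square bracket equals $\cW^\pm(z)+O(\theta e^{-4\kappa|x|})|z|$. Using also $\|G^{-1}v-\Phi'\|\le C\theta$ and \eqref{eq:a}, we obtain
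\[
 \hat z_t-L_0\hat z+(D\hat z)_x=a\Phi'+\hat h,\qquad |\ell(\hat z)|\le C\theta|z|_\loc,
\]
with
\begin{equation}\label{eq:Ihat}
 \hat{\mathcal I}:=\|\hat z(0)\|+\tn{\hat h}\le C\big(\mathcal I+\cW(z)+\theta N(z)\big).
\end{equation}

\emph{Step 2: localization of the data.} Let $y^\pm$ solve the diagonal systems
\[
 y^\pm_t+(\Lambda^\pm y^\pm-y^\pm_x)_x=\mathbf 1_{\{\pm x\ge1\}}\hat h,\qquad y^\pm(0)=\mathbf 1_{\{\pm x\ge1\}}\hat z(0).
\]
Lemma~\ref{lem:scalar}(a) gives $N(y^\pm)\le C\hat{\mathcal I}$. The remainder $Z=\hat z-\chi_+y^+-\chi_-y^-$ satisfies
\begin{equation}\label{eq:Z}
 Z_t-L_0Z+(DZ)_x=a\Phi'+h_1,\qquad Z(0)=\mathbf 1_{\{|x|<1\}}\hat z(0),
\end{equation}
where $|h_1|\le\mathbf 1_{\{|x|<1\}}|\hat h|+Ce^{-4\kappa|x|}\sum_\pm(|y^\pm|+|y^\pm_x|)$. Hence
\[
 \|Z(0)\|_Y+\int_0^T\|h_1\|_Y\dd t\le C\hat{\mathcal I}.
\]

\emph{Step 3: the weighted estimate.} For $\pm x\ge1$, both $D$ and $W$ are diagonal in the basis $(r_i^\pm)$. Therefore $\|(DZ)_x\|_Y\le C\theta\|Z\|_{Y^1}$. By Lemma~\ref{lem:semi}, problem \eqref{eq:Z} has a solution in $L^1(0,T;Y^1)$. It coincides with $Z$, by uniqueness in the larger space $L^1_{-\kappa}$.

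Let $Z^\perp=(I-\Pi)Z$. The projection $I-\Pi$ annihilates $a\Phi'$, so Duhamel's formula and Lemma~\ref{lem:semi} give
\[
 \int_0^T\|Z^\perp\|_{Y^1}\dd t\le C\hat{\mathcal I}+C\theta\int_0^T\|Z\|_{Y^1}\dd t .
\]
The remaining component is $\Pi Z=(\ell(Z)-\ell(Z^\perp))\Phi'$, and $|\ell(Z)|\le C\theta|z|_\loc+C\sum_\pm|y^\pm|_\loc$. For small $\theta$ we conclude that $\int_0^T\|Z\|_{Y^1}\dd t\le C(\hat{\mathcal I}+\theta N(z))$. It follows that $N(z)\le C(\hat{\mathcal I}+\theta N(z))$. We insert \eqref{eq:Ihat} and absorb the terms $C\theta N(z)$.
\end{proof}

\subsection{Estimates on $\R$}

\begin{proposition}[Linear estimate]\label{prop:lin}
There is $\theta>0$ with the following property. If \eqref{eq:boot} holds on $[0,T]$ and $S(w)+S(\vo)\le\theta$, then every regular solution of \eqref{eq:lin} satisfies
\[
 \sup_{t\le T}\|z(t)\|+N(z)+S(z)+\int_0^T|a|\dd t\le C\big(\|z(0)\|+\tn{h}\big).
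\]
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:outer} and~\ref{lem:inner} give $N(z)+S(z)\le C(\mathcal I+\cW(z))\le C\mathcal I+C\theta S(z)$. For small $\theta$ this bounds $N(z)$ and $S(z)$, and \eqref{eq:a} bounds $a$. Lemma~\ref{lem:scalar}(a) gives $\|\chi_\pm z(t)\|\le CS(z)$. With $\chi_0=1-\chi_+-\chi_-$, the function $\chi_0z$ solves the heat equation with a source whose $L^1$ norm is at most $C(N(z)+\int|a|+\tn h)$. This bounds $\|\chi_0z(t)\|$.
\end{proof}

We fix this value of $\theta$.

\begin{theorem}[Bound on the temporal variation]\label{thm:temporal}
If $\delta$ is small enough, then $u$ and $X$ exist for all time, the assumptions of Proposition~\ref{prop:lin} hold for every $T$, and
\[
 \sup_{t\ge0}\big(\|U(t)\|_\BV+|\sigma(t)|+\|w(t)\|\big)+\int_0^\infty\big(|w|_\loc+|\sigma'|\big)\dd t\le C\delta .
\]
Moreover, every regular solution of $\cL z=0$ satisfies $\|z(t)\|\le C\|z(0)\|$ for all $t\ge0$.
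\end{theorem}

\begin{proof}
The quantity
\[
 m(T)=\sup_{t\le T}\big(\|U(t)\|_\BV+\|w(t)\|\big)+S(w)+S(\vo)
\]
is continuous in $T$, and $m(0)\le C\delta$. Suppose $m(T)\le\theta$. Proposition~\ref{prop:lin} with $z=w$, $a=\sigma'$, $h=0$ gives
\[
 \sup_{t\le T}\|w(t)\|+N(w)+S(w)+\int_0^T|\sigma'|\dd t\le C\delta .
\]
By Lemma~\ref{lem:split} we then have $\tn{\psi_t}\le C\delta$ and $\sup_{t\le T}\|\vo(t)\|\le C\delta$. Proposition~\ref{prop:lin} with $z=\vo$, $a=0$, $h=-\psi_t$ gives $S(\vo)\le C\delta$. The variation in time now controls the variation in space:
\[
 \|U_x(t)\|\le\|U_x(0)\|+\|\vo(t)\|+\|\vo(0)\|+\tn{\psi_t}\le C\delta .
\]
Since $U(t,-\infty)$ is constant, also $\|U(t)\|_\infty\le C\delta$. Thus $m(T)\le\theta$ implies $m(T)\le C\delta$. If $C\delta<\theta$, a continuation argument proves the first claims.

Now let $\cL z=0$ and put $\alpha(t)=\ell(z)/\ell(v)$. The function $z-\alpha v$ satisfies \eqref{eq:lin} with $a=-\alpha'$ and $h=0$. Proposition~\ref{prop:lin} yields
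\[
 \|z(t)\|\le\|(z-\alpha v)(t)\|+C|\alpha(0)|+C\int_0^t|\alpha'|\le C\|z(0)\|. \qedhere
\]
\end{proof}

\section{Statement and proof of the main theorem}\label{sec:main}

We return to the original variables. Let $\Phi^0$ be the step function equal to $u^\pm$ on $\R^\pm$.

\begin{theorem}[Vanishing viscosity near a large shock]\label{thm:main}
Assume \textup{(H1)--(H3)}. There are $\delta_0,C>0$ such that the following holds whenever $\|\varphi\|_\BV\le\delta_0$.
\begin{itemize}
\item[(i)] For every $\eps>0$, problem \eqref{eq:visc} has a global solution. There is a Lipschitz curve $X^\eps$ with $X^\eps(0)=0$ such that
\[
 \sup_{t\ge0}\Big\|u^\eps(t)-\Phi\Big(\frac{\cdot-X^\eps(t)}{\eps}\Big)\Big\|_\BV+\|\dot X^\eps\|_{\BV(0,\infty)}\le C\|\varphi\|_\BV .
\]
\item[(ii)] The solutions corresponding to two such perturbations $\varphi_1,\varphi_2$ satisfy
\[
 \|u_1^\eps(t)-u_2^\eps(t)\|\le C\|\varphi_1-\varphi_2\|\qquad\text{for all }t\ge0,\ \eps>0 .
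\]
\item[(iii)] As $\eps\to0$, we have $u^\eps(t)\to u(t)$ in $L^1_\loc$ and $X^\eps(t)\to X(t)$ for every $t\ge0$. The limit is a weak solution of $u_t+f(u)_x=0$ with datum $\Phi^0+\varphi$. It satisfies $\|u(t)-\Phi^0(\cdot-X(t))\|_\BV\le C\|\varphi\|_\BV$ and the estimate in (ii). For a.e.\ $t$, its jump at $X(t)$ has a viscous profile.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of (i) and (ii)]
Both statements are invariant under scaling, so let $\eps=1$. We take $X^1=0$ for $t\le1$ and use the curve of Section~\ref{sec:frame} afterwards. Then (i) follows from \eqref{eq:short} and Theorem~\ref{thm:temporal}.

For (ii), we may assume $\varphi_1-\varphi_2\in L^1$. Let $u^\tau$ be the solution with perturbation $(1-\tau)\varphi_1+\tau\varphi_2$. The function $z=\partial_\tau u^\tau$ solves the equation linearized at $u^\tau$, with datum $\varphi_2-\varphi_1$, and it is regular for $t>0$. The short time bound and Theorem~\ref{thm:temporal} give $\|z(t)\|\le C\|\varphi_1-\varphi_2\|$. We integrate over $\tau\in[0,1]$.
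\end{proof}

For (iii) we need a standard form of finite propagation speed.

\begin{lemma}[Localization]\label{lem:loc}
Let $u_1,u_2$ solve $u_t+f(u)_x=\eps u_{xx}$ with values in a fixed bounded set. Let $-\infty\le x_1<x_2\le\infty$, and suppose $|u_1-u_2|(0,x)\le Ce^{-2\kappa d(x)/\eps}$, where $d$ is the distance to the complement of $(x_1,x_2)$. Then there is a constant $c_*$, independent of $\eps$, $x_1$ and $x_2$, such that
\[
 \int_{x_1+c_*t}^{x_2-c_*t}|u_1-u_2|(t,x)\dd x\le C\eps
\]
whenever the interval of integration is nonempty.
\end{lemma}

\begin{proof}
Scale to $\eps=1$. The difference solves $z_t+(\bar Az)_x=z_{xx}$ with a bounded matrix $\bar A$. By Duhamel's formula and Gronwall's lemma, this equation amplifies the norms of $L^1(e^{\pm\kappa x}\dd x)$ by at most $Ce^{\kappa c_*t}$, for some $c_*$. Split the datum into two parts, bounded by $C\min(1,e^{-2\kappa(x-x_1)})$ and $C\min(1,e^{-2\kappa(x_2-x)})$. Use the weight $e^{\kappa(x-x_1)}$ for the first part and $e^{\kappa(x_2-x)}$ for the second.
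\end{proof}

\begin{proof}[Proof of (iii)]
All perturbations below have $\BV$ norm at most $C\|\varphi\|_\BV$. We decrease $\delta_0$ so that (i), (ii) and Theorem~\ref{thm:BB} apply to all of them. By Lemma~\ref{lem:loc}, replacing $\varphi$ by $\varphi\mathbf 1_{[-R,R]}$ with $R$ large changes $u^\eps(t)$ on a given compact set by $O(\eps)$ in $L^1$. We may therefore assume that $\varphi$ is supported in $[-R,R]$. Comparison with the constant solutions $u^\pm$ then gives
\begin{equation}\label{eq:tails}
 \int_{|x|>R+c_*t}|u^\eps(t)-\Phi^0|\dd x\le C\eps .
\end{equation}

\emph{Step 1: approximate semigroups.} For $\bar u=\Phi^0(\cdot-\xi)+\varphi$, let $\Sigma^\eps_t\bar u$ be the viscous solution with datum $\Phi((\cdot-\xi)/\eps)+\varphi$. Consider two such functions $\bar u_1,\bar u_2$. Between $\xi_1$ and $\xi_2$ they differ by at least $|u^+-u^-|/2$, so
\[
 |\xi_1-\xi_2|+\|\varphi_1-\varphi_2\|\le C\|\bar u_1-\bar u_2\| .
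\]
Translating by $\xi_1-\xi_2$ and using (i) and (ii), we get
\begin{equation}\label{eq:lip}
 \|\Sigma^\eps_t\bar u_1-\Sigma^\eps_t\bar u_2\|\le C\|\bar u_1-\bar u_2\| .
\end{equation}
By (i), $\Sigma^\eps_h\bar u_1$ is again a translate of $\Phi(\cdot/\eps)$ plus a small perturbation. Also $\|\Phi(\cdot/\eps)-\Phi^0\|\le C\eps$. Hence
\begin{equation}\label{eq:semi}
 \|\Sigma^\eps_{t+h}\bar u_1-\Sigma^\eps_t\bar u_2\|\le C\big(\|\Sigma^\eps_h\bar u_1-\bar u_2\|+\eps\big).
\end{equation}

\emph{Step 2: a subsequential limit.} Duhamel's formula and (i) give
\begin{equation}\label{eq:time}
 \|u^\eps(t+h)-u^\eps(t)\|\le C\big(h+\sqrt{\eps h}\big).
\end{equation}
By the theorems of Helly and Arzel\`a--Ascoli, and by \eqref{eq:tails}, there is a sequence $\eps_k\to0$ such that $\|u^{\eps_k}(t)-u(t)\|\to0$ for all $t$ and $X^{\eps_k}\to X$ locally uniformly. The limit $u$ is a weak solution. It is Lipschitz in time with values in $\Phi^0+L^1$ and satisfies the stated $\BV$ bound, and $u(t)-\Phi^0$ has compact support. By \eqref{eq:semi},
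\begin{equation}\label{eq:subseq}
 \|\Sigma_h^{\eps_k}u(t)-u(t+h)\|\to0\qquad\text{for all }t,h\ge0 .
\end{equation}
Define
\[
 e(t,h)=\limsup_{\eps\to0}\|\Sigma^\eps_hu(t)-u(t+h)\| .
\]
By \eqref{eq:time}, $e(t,h)\le Ch$. We will show that $e(t,h)=o(h)$ as $h\to0$, for a.e.\ $t$.

\emph{Step 3: the large jump has a profile.} For a.e.\ $t$, the states $b^\pm=u(t,X(t)\pm)$ and the speed $\sigma=\dot X(t)$ satisfy the Rankine--Hugoniot relation
\[
 f(b^+)-\sigma b^+=f(b^-)-\sigma b^-=:c .
\]
This follows by integrating the equation over thin strips around the curve. Fix such a time $t$. We seek a solution of $\Psi'=f(\Psi)-\sigma\Psi-c$ of the form
\[
 \Psi=\Psi_0+Z,\qquad \Psi_0=\Phi+\sum_\pm\chi_\pm(b^\pm-u^\pm),\qquad Z\in W^{1,1},\quad \ell(Z)=0 .
\]
The equation reads $Z'-A_0Z=\mathcal N(Z)$, where $\mathcal N(Z)=f(\Psi)-\sigma\Psi-c-\Psi_0'-A_0Z$. By \eqref{eq:decay} and the two expressions for $c$, we have $\|\mathcal N(0)\|\le C\|\varphi\|_\BV$. The derivative of $\mathcal N$ is multiplication by $Df(\Psi)-\sigma I-A_0=O(\|\varphi\|_\BV+\|Z\|_\infty)$. Lemma~\ref{lem:ode} and the contraction principle give a solution with $\|Z\|_{W^{1,1}}\le C\|\varphi\|_\BV$.

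Let $\bar u^\sharp$ be equal to $b^\pm$ for $\pm(x-X(t))>0$. The traveling wave $\Psi((x-X(t)-\sigma h)/\eps)$ is an exact viscous solution in the variables $(h,x)$. Its datum is within $C\eps$ of that of $\Sigma^\eps\bar u^\sharp$ in $L^1$. By (ii),
\begin{equation}\label{eq:riemann}
 \|\Sigma^\eps_h\bar u^\sharp-\bar u^\sharp(\cdot-\sigma h)\|\to0\qquad\text{as }\eps\to0 .
\end{equation}

\emph{Step 4: the local error.} Let $I_h=\{x:|x-X(t)|\le c_*h\}$. Restrict $u(t)$ to $x>X(t)$ and extend it to the left by $b^+$. By Lemma~\ref{lem:loc}, the viscous solution with this datum differs from $\Sigma_h^\eps u(t)$ by $O(\eps)$ in $L^1$ to the right of $I_h$. The same construction works on the left. By Theorem~\ref{thm:BB} and the tail bound \eqref{eq:tails}, applied to the datum $u(t)$, the whole family $\Sigma^\eps_hu(t)$ converges in $L^1(\R\setminus I_h)$. By \eqref{eq:subseq}, its limit is $u(t+h)$.

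To treat $I_h$, let $\bar u^h$ equal $u(t)$ on $I_{2h}$ and $\bar u^\sharp$ elsewhere. Then $\|\bar u^h-\bar u^\sharp\|=o(h)$. Lemma~\ref{lem:loc}, \eqref{eq:lip} and \eqref{eq:riemann} give
\[
 \limsup_{\eps\to0}\|\Sigma_h^\eps u(t)-\bar u^\sharp(\cdot-\sigma h)\|_{L^1(I_h)}\le C\|\bar u^h-\bar u^\sharp\|=o(h).
\]
By \eqref{eq:subseq}, the same bound holds with $u(t+h)$ in place of $\Sigma^\eps_hu(t)$. Thus $e(t,h)=o(h)$.

\emph{Step 5: conclusion.} Fix $T>0$, and for $0\le t\le T$ set
\[
 \mathcal E(t)=\limsup_{\eps\to0}\|\Sigma^\eps_{T-t}u(t)-u(T)\| .
\]
By \eqref{eq:semi}, $|\mathcal E(t+h)-\mathcal E(t)|\le Ce(t,h)$. So $\mathcal E$ is Lipschitz, and its derivative vanishes a.e. Since $\mathcal E(T)=0$, we get $\mathcal E(0)=0$, that is, $u^\eps(T)\to u(T)$. Every limit point of $X^\eps(T)$ is the position of the only large jump of $u(T)$, so $X^\eps(T)\to X(T)$. The estimate in (ii) passes to the limit by Fatou's lemma.
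\end{proof}

\begin{remark}
The data in \eqref{eq:visc} contain the shock layer from the start. By (ii), the limit is unchanged if $\varphi$ is replaced by $\varphi^\eps$ with $\|\varphi^\eps\|_\BV\le\delta_0$ and $\|\varphi^\eps-\varphi\|\to0$. We do not treat the sharp datum $\Phi^0+\varphi$. On the scale of the layer it is a large perturbation of $\Phi$, whereas (H3) is a local condition.
\end{remark}

\section{An example}\label{sec:example}

Consider the rotationally invariant flux $f(u)=|u|^2u$ on $\R^2$, with $u^-=(\alpha,0)$ and $u^+=(\beta,0)$ for \emph{any} $\alpha>\beta>0$. The shock speed is $s=\alpha^2+\alpha\beta+\beta^2$. On the first axis, $Df$ has the eigenvalues $|u|^2$ and $3|u|^2$, with eigenvectors $(0,1)$ and $(1,0)$. Since $\alpha^2<s<3\alpha^2$ and $3\beta^2<s$, hypothesis (H1) holds with $p=2$ in the frame of the shock. The profile is $\Phi=(\phi,0)$, where
\[
 \phi'=(\phi-\alpha)(\phi-\beta)(\phi+\alpha+\beta),
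\]
and $A_0=\operatorname{diag}(3\phi^2-s,\ \phi^2-s)$.

Condition (H3c) is immediate. Condition (H3b) holds because $\phi^2-s\le\alpha^2-s<0$, so the second component of a bounded solution of $z'=A_0z$ vanishes. For (H3a), an eigenfunction with $\mu\ne0$ and $\Re\mu\ge0$ decays exponentially and has mean zero. The primitive $Z$ of either component therefore vanishes at $\pm\infty$ and solves $\mu Z=Z''-bZ'$ with a real coefficient $b$. Then
\[
 (|Z|^2)''-b(|Z|^2)'=2\Re\mu\,|Z|^2+2|Z'|^2\ge0,
\]
and the maximum principle gives $Z=0$. Theorem~\ref{thm:main} thus applies to all these shocks, with perturbations in both components.

\section{Conclusion}\label{sec:concl}

Near a large Lax shock, spectral stability of the profile is enough for the viscous approximations to obey the same $\BV$ and $L^1$ estimates as for small data, and to converge. Two facts drive the proof. The first is that the layer has finite total variation in time, which allows the two sides of the shock to be estimated separately. The second is that diagonalizing the equation as an ODE in $x$ leaves only source terms that are transversal, localized, or made of two-point determinants, as in \eqref{eq:key}.

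Three questions remain. One is the formation of the layer from a sharp jump. Another is the case of several large shocks, where a condition on repeated reflections, as in \cite{Schochet,LT}, should be needed. The last is a large shock with a viscosity matrix other than the identity. For such a matrix the wave speed no longer drops out of the analogue of \eqref{eq:ric}.

\appendix
\section{Spectral properties of the profile}\label{app}

The system $z'=A_0z$ has exponential dichotomies on both half-lines, with rates at least $7\kappa$; see \cite{Coppel}. A solution that grows no faster than $e^{\kappa|x|}$ is therefore bounded, and by (H3b) it is a multiple of $\Phi'$.

\begin{proof}[Proof of Lemma~\ref{lem:ode}]
First replace $A_0$ by $A^\pm$ on $\R^\pm$. On each half-line, the equation $z'-A^\pm z=h$ is solvable in $W^{1,1}_\beta$ for every $h\in L^1_\beta$. Its homogeneous solutions form a space of dimension $p$ on $\R^+$ and of dimension $n-p+1$ on $\R^-$. Matching at $x=0$ imposes $n$ conditions, so the operator is Fredholm of index $1$. By \eqref{eq:decay}, $\partial_x-A_0$ is a compact perturbation of it. The kernel of $\partial_x-A_0$ is $\R\Phi'$, so this operator is onto. Since $\ell(\Phi')=1$, the claim holds for $A=A_0$. It persists under small bounded perturbations of $A_0$.
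\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:semi}]
The operator $WL_0W^{-1}$ equals $\partial_x^2$ plus lower order terms with bounded smooth coefficients. By \eqref{eq:decay}, these coefficients converge exponentially as $x\to\pm\infty$. The operator therefore generates an analytic semigroup on $L^1$, with domain $W^{2,1}$ and with the stated smoothing bound. The limiting operators are diagonal, and their symbols at frequency $\xi$ have real parts
\[
 -\xi^2+\kappa^2-\kappa|\lambda_i^\pm|\le-7\kappa^2 .
\]
Hence, for $\Re\mu>-7\kappa^2$, the limiting eigenvalue equations have no imaginary spatial exponents. They have $n$ stable and $n$ unstable ones, as one sees for large real $\mu$. As in the previous proof, $L_0-\mu$ is Fredholm of index zero on $Y$. The spectrum in this half-plane thus consists of isolated eigenvalues of finite multiplicity. By sectoriality, it suffices to show that the only eigenvalue with $\Re\mu\ge0$ is $\mu=0$ and that it is algebraically simple; see \cite[Section~1.5]{Henry}.

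Every $z$ in the domain satisfies $|z|+|z'|\le Ce^{\kappa|x|}$. Its incoming components and their derivatives are integrable on the respective half-lines and decay exponentially.

Let $L_0z=\mu z$ with $\mu\ne0$ and $\Re\mu\ge0$. On $\R^+$, an outgoing component solves $z_i''-\lambda_i^+z_i'-\mu z_i=O(e^{-3\kappa x})$. The roots of $\nu^2-\lambda_i^+\nu=\mu$ satisfy $\Re\nu_1<0$ and $\Re\nu_2=\lambda_i^+-\Re\nu_1>\kappa$. The growth bound excludes the second mode, so $z_i$ decays exponentially. The same holds on $\R^-$. Thus $z\in L^2$, and $z=0$ by (H3a).

Let $O^\pm$ be the span of the outgoing eigenvectors on $\R^\pm$. If $L_0z=0$, then $z'-A_0z=c$ is constant. The incoming components of $z'-A_0z$ are integrable, so $c\in O^+\cap O^-$. By (H3c), $c=0$, and therefore $z$ is a multiple of $\Phi'$. If $L_0z=\Phi'$, then $z'-A_0z=\Phi+c$, and the same argument gives $u^\pm+c\in O^\pm$. This would imply $u^+-u^-\in O^++O^-$, contrary to (H3c).
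\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BR} J. Badwaik and A. M. Ruf, \emph{Convergence rates of monotone schemes for conservation laws with discontinuous flux}, SIAM J. Numer. Anal. 58 (2020), 607--629.
\bibitem{BB} S. Bianchini and A. Bressan, \emph{Vanishing viscosity solutions of nonlinear hyperbolic systems}, Ann. of Math. 161 (2005), 223--342.
\bibitem{Bbook} A. Bressan, \emph{Hyperbolic Systems of Conservation Laws. The One-Dimensional Cauchy Problem}, Oxford University Press, 2000.
\bibitem{Bsurvey} A. Bressan, \emph{One dimensional hyperbolic conservation laws: past and future}, arXiv:2310.16707.
\bibitem{BC} A. Bressan and R. M. Colombo, \emph{Unique solutions of $2\times2$ conservation laws with large data}, Indiana Univ. Math. J. 44 (1995), 677--725.
\bibitem{CKV} G. Chen, M.-J. Kang, and A. F. Vasseur, \emph{From Navier--Stokes to BV solutions of the barotropic Euler equations}, preprint, 2024.
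\bibitem{Chern} I-L. Chern, \emph{Stability theorem and truncation error analysis for the Glimm scheme and for a front tracking method for flows with strong discontinuities}, Comm. Pure Appl. Math. 42 (1989), 815--844.
\bibitem{Coppel} W. A. Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.
\bibitem{CST} A. Corli and M. Sabl\'e-Tougeron, \emph{Perturbations of bounded variation of a strong shock wave}, J. Differential Equations 138 (1997), 195--228.
\bibitem{DiPerna} R. J. DiPerna, \emph{Convergence of approximate solutions to conservation laws}, Arch. Ration. Mech. Anal. 82 (1983), 27--70.
\bibitem{GZ} R. Gardner and K. Zumbrun, \emph{The gap lemma and geometric criteria for instability of viscous shock profiles}, Comm. Pure Appl. Math. 51 (1998), 797--855.
\bibitem{GX} J. Goodman and Z. Xin, \emph{Viscous limits for piecewise smooth solutions to systems of conservation laws}, Arch. Ration. Mech. Anal. 121 (1992), 235--265.
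\bibitem{GMWZ} O. Gu\`es, G. M\'etivier, M. Williams, and K. Zumbrun, \emph{Existence and stability of multidimensional shock fronts in the vanishing viscosity limit}, Arch. Ration. Mech. Anal. 175 (2005), 151--244.
\bibitem{Henry} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{KM} S. Karlin and J. McGregor, \emph{Coincidence probabilities}, Pacific J. Math. 9 (1959), 1141--1164.
\bibitem{Lewicka} M. Lewicka, \emph{Well-posedness for hyperbolic systems of conservation laws with large BV data}, Arch. Ration. Mech. Anal. 173 (2004), 415--445.
\bibitem{LT} M. Lewicka and K. Trivisa, \emph{On the $L^1$ well posedness of systems of conservation laws near solutions containing two large shocks}, J. Differential Equations 179 (2002), 133--177.
\bibitem{MZ} C. Mascia and K. Zumbrun, \emph{Stability of large-amplitude viscous shock profiles of hyperbolic-parabolic systems}, Arch. Ration. Mech. Anal. 172 (2004), 93--131.
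\bibitem{Rousset} F. Rousset, \emph{Viscous approximation of strong shocks of systems of conservation laws}, SIAM J. Math. Anal. 35 (2003), 492--519.
\bibitem{Sattinger} D. H. Sattinger, \emph{On the stability of waves of nonlinear parabolic systems}, Adv. Math. 22 (1976), 312--355.
\bibitem{Schochet} S. Schochet, \emph{Sufficient conditions for local existence via Glimm's scheme for large BV data}, J. Differential Equations 89 (1991), 317--354.
\bibitem{Yu} S.-H. Yu, \emph{Zero-dissipation limit of solutions with shocks for systems of hyperbolic conservation laws}, Arch. Ration. Mech. Anal. 146 (1999), 275--370.
\bibitem{ZH} K. Zumbrun and P. Howard, \emph{Pointwise semigroup methods and stability of viscous shock waves}, Indiana Univ. Math. J. 47 (1998), 741--871.
\end{thebibliography}

\end{document}
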